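# Kudla's modularity conjecture for arithmetic special cycles of every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generating series of arithmetic special cycles of any codimension $r$, on the integral model of a GSpin Shimura variety over $\mathbb Q$, is a Siegel modular form of genus $r$ with values in the Gillet–Soulé arithmetic Chow group.

## 1. Introduction

Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$, $n\ge1$, and let $L\subset V$ be an even lattice. Let $\Sigma$ be a finite set of primes containing those at which $L$ is not maximal. For maximal $L$ one may take $\Sigma=\emptyset$. Let $\mathcal M$ be the integral model over $\mathbb Z[\Sigma^{-1}]$ of the associated GSpin Shimura variety.

The special cycles, equipped with the Green currents of Kudla and Garcia–Sankaran, give classes $\widehat Z(T,\mu,v)\in\widehat{\mathrm{CH}}{}^r_{\mathbb C}(\mathcal M)$, defined in §2. Kudla's conjecture ([K]; see [BZ, Conjecture 6.1]) asserts that
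$$\widehat\Theta_r(\tau)=\sum_{T\in\mathrm{Sym}_r(\mathbb Q)}\ \sum_{\mu\in(L^\vee/L)^r}\widehat Z(T,\mu,v)\,q^T\mathfrak e_\mu,\qquad \tau\in\mathbb H_r,\quad v=\operatorname{Im}\tau,$$
is modular. Here $q^T=e(\operatorname{tr}T\tau)$ and $e(t)=e^{2\pi it}$. The weight is $k=1+n/2$, and the representation is the Weil representation $\rho_{L,r}$ of $\mathrm{Mp}_{2r}(\mathbb Z)$.

### Previous results

* **Divisors.** The case $r=1$ follows from Howard–Madapusi [HM1] and Ehlen–Sankaran [ES], after earlier cases in [KRY, BBK]. Unitary analogues for divisors are due to Bruinier–Howard–Kudla–Rapoport–Yang [BHKRY], He–Shi–Yang [HSY] and Qiu [Q].
* **Shimura curves.** Kudla–Rapoport–Yang [KRY] treat $(n,r)=(1,2)$ by explicit comparison with the derivative of an Eisenstein series.
* **Without Green currents.** Modularity in ordinary Chow groups is due to Borcherds, W. Zhang and Bruinier–Raum [B2, Z, BR] on the generic fibre. Howard–Madapusi [HM2] proved it on regular integral models. Raum [R] treats unitary generic fibres.
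* **Single Fourier–Jacobi coefficients.** For anisotropic spaces over totally real fields, Sankaran [S] proved their modularity in the arithmetic Chow group of the generic fibre. He left Siegel modularity open.

### The new result

**Theorem.** *Let $1\le r\le n+1$. There exist*

* *finitely many classes $\widehat Z_i\in\widehat{\mathrm{CH}}{}^r_{\mathbb C}(\mathcal M)$;*
* *holomorphic Siegel modular forms $f_i$ of weight $k$ and representation $\rho_{L,r}$;*
* *a smooth family $\Psi(\tau)$ of smooth $\mathbb C[(L^\vee/L)^r]$-valued $(r-1,r-1)$-forms on $\mathcal M(\mathbb C)$, of moderate growth in $\tau$, transforming with weight $k$ and representation $\rho_{L,r}$;*

*such that, Fourier coefficient by Fourier coefficient,*
$$\widehat\Theta_r(\tau)=\sum_if_i(\tau)\widehat Z_i+(0,\Psi(\tau)).$$

This is the notion of modularity used in [ES, S, HSY], with smooth forms in place of currents. All $T$ are included, singular and indefinite ones among them. The model $\mathcal M$ need not be regular.

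**Corollary.** *Let $\iota$ be a linear functional on $\widehat{\mathrm{CH}}{}^r_{\mathbb C}(\mathcal M)$ such that $\eta\mapsto\iota(0,\eta)$ is continuous on smooth forms. Then $\iota(\widehat\Theta_r)$ converges absolutely to a smooth Siegel modular form of moderate growth.*

This follows by applying $\iota$ to the theorem. It covers arithmetic intersection numbers with proper cycles, whenever these are defined.

The theorem concerns the Gillet–Soulé group of $\mathcal M$ itself. When $V$ is isotropic, $\mathcal M$ is not proper, and we make no claim about boundary corrections on a compactification. Unitary groups are not treated.

### Method

As in [Z], the series is formally invariant under the Siegel parabolic. One must prove that it converges and that its Fourier–Jacobi coefficients are Jacobi forms. There are three main steps.

1. We construct exact arithmetic relations among the divisors on a special cycle $\mathcal Z(S)$, which may be neither flat nor equidimensional (§5). We restrict Borcherds products of auxiliary prime level $\ell$, handling improper intersections in the spirit of [BHY, HM1, HSY]. We then glue the results for two primes $\ell$.
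2. We show that the arithmetic classes in question lie in a Banach space, even when $\mathcal M(\mathbb C)$ is not compact (§§3, 7).
3. We prove that the cycle classes grow polynomially in this space (§§6, 7). The idea of combining a quantitative Sturm bound with reduction theory is Pollack's [P]. We need a version for non-holomorphic forms that is uniform in the representation.

The modularity theorems of [BR] and [HM2] are not used.

## 2. Definitions and quoted results

### 2.1. The Shimura variety

Write $[x,y]=Q(x+y)-Q(x)-Q(y)$, and $Q(x)=\frac12([x_i,x_j])$ for a tuple $x$. Let $D$ be a component of
$$\{z\in V_{\mathbb C}:[z,z]=0,\ [z,\bar z]<0\}/\mathbb C^\times .$$
The orbifold $\mathcal M(\mathbb C)$ is a finite union of quotients $\Gamma\backslash D$, each attached to a lattice in the genus of $L$. We write analytic formulas on one component and call its lattice $L$. Currents on that component are $\Gamma$-invariant currents on $D$.

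The tautological bundle $\omega$ has the metric $\|z\|^2=-[z,\bar z]/(4\pi e^{\gamma_E})$ of [HM1], where $\gamma_E$ is Euler's constant. Let $\Omega$ be the Chern form of $\omega^{-1}$.

A vector $x\in V_{\mathbb R}$ defines the section $s_x=[x,\cdot]$ of $\omega^{-1}$. For a tuple $x$, let $D_x$ be the common zero locus of the $s_{x_i}$ and $\delta_x$ its integration current.

We use the following results from [HM1, §6 and Theorem A]; see also [HM2, §2].

**(S1) Special cycles.** Each connected $\mathcal M$-scheme $U$ has a positive definite quadratic space of special quasi-endomorphisms. It contains disjoint subsets $V_\mu(U)$, $\mu\in L^\vee/L$, with $V_\mu\pm V_{\mu'}\subset V_{\mu\pm\mu'}$ and $Q\equiv Q(\mu)\bmod\mathbb Z$ on $V_\mu$.

The stack $\mathcal Z(T,\mu)$ of tuples $x\in\prod V_{\mu_i}$ with $Q(x)=T$ is finite and unramified over $\mathcal M$. Its pullback to $D$ is $\bigsqcup D_x$, over $x\in\mu+L^r$ with $Q(x)=T$. For a scalar $t>0$, the stack $\mathcal Z(t,\mu)$ is étale locally a disjoint union of Cartier divisors.

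**(S2) Obstructions** [HM1, §6.5]. Let $U\subset\tilde U$ be a square-zero thickening and $x\in V_\mu(U)$. There is a canonical section $\mathrm{obst}_x\in H^0(\tilde U,\omega^{-1})$ whose zero scheme is the locus to which $x$ lifts. It is defined by parallel transport of the de Rham realization, after embedding in a self-dual lattice. Thus it is functorial and additive in $x$, and over $\mathbb C$ it is the restriction of $s_x$.

**(S3) Level structure.** Shrinking the level at a prime $\ell$ gives finite étale covers $\mathcal M'\to\mathcal M[1/\ell]$, which are schemes for small enough level. For any $N$, at small enough level, the $\ell$-adic realization defines sets $V_{\bar x}$ for $\bar x\in\ell^{-1}L^\vee/\ell^NL$. These refine the $V_\mu$ and satisfy (S1) and (S2).

**(S4) Borcherds products.** Let $F=\sum c_F(m,\mu)q^m\mathfrak e_\mu^\vee$ be weakly holomorphic of weight $2-k$ and representation $\rho_L^\vee$, with rational coefficients. After replacing $F$ by a multiple, there is a rational section $\psi(F)$ of $\omega^{c_F(0,0)}$ on $\mathcal M$ with
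$$\operatorname{div}\psi(F)=\sum_{t>0,\,\mu}c_F(-t,\mu)\mathcal Z(t,\mu),\qquad-\log\|\psi(F)\|^2=\Phi(F).$$
Here $\Phi(F)$ is the regularized theta lift of [B1]. The same holds on $\mathcal M'$, at small enough level, for any sublattice of $L$ of $\ell$-power index.

### 2.2. Arithmetic Chow groups

Put $dd^c=\frac i{2\pi}\partial\bar\partial$. Let $\mathcal A^r$ be the space of pairs $(Z,g)$, where $Z$ is a codimension $r$ cycle on $\mathcal M$ with complex coefficients and $g$ is any $(r-1,r-1)$-current. We divide by the $\mathbb C$-span of the pairs
$$(\operatorname{div}f,-\log|f|^2\delta_W)\qquad\text{and}\qquad(0,\partial u+\bar\partial u'),$$
where $f$ is a rational function on an integral substack $W$ of codimension $r-1$. Put $a(g)=(0,g)$.

The group $\widehat{\mathrm{CH}}{}^r_{\mathbb C}(\mathcal M)\subset\mathcal A^r$ consists of the classes whose curvature $dd^cg+\delta_Z$ is smooth [GiS]. The usual condition $F_\infty^*g=(-1)^{r-1}g$ cuts out a direct summand containing our classes. We may project to it at the end, so we ignore it.

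The arithmetic Chern class of $\omega^{-1}$ acts by
$$\hat c:\mathcal A^{r-1}\to\mathcal A^r,\qquad (W,g)\mapsto(\operatorname{div}_W\sigma,\ -\log\|\sigma\|^2\delta_W+\Omega\wedge g),$$
where $\sigma$ is a rational section of $\omega^{-1}|_W$. On a stack we allow formal roots of rational sections of powers.

Let $\mathsf Z^r(\mathcal M)$ be the group of rational cycles modulo rational equivalence inside the fibres $\mathcal M_{\mathbb F_p}$. It is the direct sum of the horizontal cycles and one summand for each $p$. The map $Z\mapsto(Z,0)\in\mathcal A^r$ is well defined on it.

### 2.3. The cycles

For a finite unramified $\mathcal Z\to\mathcal M$, let $[\mathcal Z]_j$ be the part of dimension $n+1-j$ of
$$c(\omega^{-1})^j\cap s(\mathcal Z,\mathcal M),$$
where $s$ is the Segre class of the normal cone. This construction commutes with étale base change. If $\mathcal Z_{\mathbb Q}$ is empty or has codimension $j$, then $[\mathcal Z]_j$ defines an element of $\mathsf Z^j(\mathcal M)$.

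By (S2), special divisors have normal bundle $\omega^{-1}$. Hence, for $T>0$ of size $j$, the class $[\mathcal Z(T,\mu)]_j$ is the part of the intersection product $\prod_i\mathcal Z(T_{ii},\mu_i)$ carried by $\mathcal Z(T,\mu)$; see [F, Chapter 6 and §20.1]. This is the cycle class of [HM2].

Define $h(T,\mu)\in\mathcal A^r$ to be $0$ if $\mathcal Z(T,\mu)=\emptyset$. Otherwise $(T,\mu)$ is $\mathrm{GL}_r(\mathbb Z)$-equivalent to $(\operatorname{diag}(T_0,0),(\mu_0,0))$ with $T_0>0$ of size $s$. We put
$$h(T,\mu)=\hat c^{\,r-s}\big([\mathcal Z(T,\mu)]_s,0\big),\qquad\operatorname{disc}T=\det T_0 .$$

### 2.4. The currents

For $x\in V_{\mathbb R}$ put
$$R(x)=e^{-\gamma_E}\|s_x\|^2,\qquad P(x)=\frac i{2\pi}\frac{\partial R(x)\wedge\bar\partial R(x)}{R(x)} .$$
Both are smooth on $D$ and quadratic in $x$. For a tuple $x\in V_{\mathbb R}^s$, let $R$ and $P$ be the sums over its entries, and set
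$$\varphi(x)=e^{-R}\sum_{i=0}^s\Omega^{s-i}\frac{P^i}{i!},\qquad\nu(x)=e^{-R}\sum_{i=0}^{s-1}(s-i)\,\Omega^{s-1-i}\frac{P^i}{i!} .$$
These are the forms $\varphi^o$ and $\nu^o$ of [GaS], and $\varphi(x)e^{-2\pi\operatorname{tr}Q(x)}$ is the Kudla–Millson form [KM]. They are $\mathrm O(s)$-invariant, $\varphi$ is closed, and
$$\varphi(x,x')=\varphi(x)\varphi(x'),\qquad\nu(x,x')=\nu(x)\varphi(x')+\varphi(x)\nu(x'),\qquad t\tfrac d{dt}\varphi(\sqrt t\,x)=-dd^c\nu(\sqrt t\,x).\tag{2.1}$$

Write
$$\varphi_b(x)=\varphi(\sqrt b\,x),\qquad \xi_b(x)=\int_1^b\nu(\sqrt t\,x)\frac{dt}t .$$
For linearly independent $x$ we have $\varphi_b(x)\to\varphi_\infty(x):=\delta_x$. The Garcia–Sankaran Green form $\xi=\xi_\infty$ satisfies $dd^c\xi(x)+\delta_x=\varphi(x)$. For the empty tuple, $\varphi=\delta=1$ and $\xi=0$.

Let $x\in V^r$ have rank $s$. Write $x=x^\circ U$, where $x^\circ$ is a basis of $\sum\mathbb Zx_i$ and $U$ is an integral $s\times r$ matrix. Put $v_x=Uv\,{}^tU$ and $X=x^\circ v_x^{1/2}$, and define
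$$g(x,v)=\xi(X)\,\Omega^{r-s}-\log\frac{\det v}{\det v_x}\;\varphi(X)\,\Omega^{r-s-1}.\tag{2.2}$$
The second term is absent if $s=r$. Finally put
$$g(T,\mu,v)=\sum_{x\in\mu+L^r,\ Q(x)=T}g(x,v),\qquad\widehat Z(T,\mu,v)=h(T,\mu)+a\big(g(T,\mu,v)\big).$$
The curvature of this class is $\sum_x\varphi(xv^{1/2})$, a Fourier coefficient of the Kudla–Millson theta series.

For $\det T\ne0$, the current $g(T,\mu,v)$ is exactly that of [GaS]. For singular $T$, the first term of (2.2) differs from their regularized integral by a $dd^c$-exact current, by (2.1). The second term is the customary $\log\det v$ correction, normalized to be $\mathrm{GL}_r(\mathbb Z)$-invariant as modularity requires.

## 3. Estimates and a closedness lemma

Constants $C,c>0$ may change from line to line. Let $|x|_z^2=[x,x]+R(x)(z)/\pi$ be the majorant at $z$, summed over the entries for a tuple. Let $B_z\subset D$ be the unit ball about $z$ for the invariant metric. For a current $g$ of order zero, let $|g|_z$ be its mass on $B_z$.

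**Lemma 3.1.** *Let $x\in V_{\mathbb R}^s$ be linearly independent, with smallest singular value $\varsigma$ for $|\cdot|_z$. Let $t_i\ge1$ and $R_t=\sum t_iR(x_i)$. For fixed $N$,*
$$e^{-2\pi\operatorname{tr}Q(x)}\int_{B_z}(1+R_t)^Ne^{-R_t}\,d\mathrm{vol}\le C\,\varsigma^{-2s}e^{-c|x|_z^2}\prod t_i^{-1}.$$

*Proof.* By homogeneity we may fix $z$. Trivialize $\omega$ near $\overline{B_z}$.

For a linearly independent tuple $e$, the map $s_e$ is a submersion at each of its zeros. The set of $|\cdot|_z$-orthonormal tuples $e$ is compact. Hence, uniformly in such $e$,
$$\operatorname{vol}\big(B_z\cap s_e^{-1}(E)\big)\le C\operatorname{Leb}(E)$$
for all Borel sets $E$ in a fixed small neighbourhood of $0$.

Given $\epsilon_i>0$, apply this to an orthonormal basis of the span of those $x_i$ with $\epsilon_i\le c\varsigma^2$. For the other indices use $1\le C\epsilon_i/\varsigma^2$. This gives
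$$\operatorname{vol}\{z'\in B_z:R(x_i)\le\epsilon_i\text{ for all }i\}\le C\varsigma^{-2s}\prod\epsilon_i .$$
Integrating, we get $\int_{B_z}e^{-R_t/8}\le C\varsigma^{-2s}\prod t_i^{-1}$.

Finally, $2\pi\operatorname{tr}Q(x)+\frac34R(x)\ge\frac\pi2|x|_{z'}^2$ at every point $z'$, and $|x|_{z'}\ge c|x|_z$ on $B_z$. ∎

For $t\ge1$, the forms $\varphi(\sqrt t\,x)$ and $t\,\nu(\sqrt t\,x)$ are bounded on $B_z$ by $C(1+|x|_z)^{2s}t^se^{-tR(x)}$. Therefore, uniformly for $1\le b\le\infty$,
$$e^{-2\pi\operatorname{tr}Q(x)}|g|_z\le C\varsigma^{-2s}e^{-c|x|_z^2}\quad\text{for}\quad g=\varphi_b(x),\ \ \xi_b(x),\ \ \varphi_b(x_1,\dots,x_{s-1})\,\xi_b(x_s).\tag{3.1}$$
Each of these currents converges weakly as $b\to\infty$ to its value at $b=\infty$. For the last two, use dominated convergence in $t$.

Fix $z_0\in D$ and put $\langle v\rangle=\|v\|+\|v^{-1}\|$. For $x\in(L^\vee)^r$, call a quantity *tame* if it is bounded by
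$$\big(e^{d(z,z_0)}\langle v\rangle(2+|xv^{1/2}|_z)\big)^C .$$

In (2.2) we have $|X|_z=|xv^{1/2}|_z$ and $\det v_x\ge\|v^{-1}\|^{-s}$. The wedge of the entries of $x^\circ$ is a nonzero lattice vector, so its length is at least $ce^{-Cd(z,z_0)}$. Hence $\varsigma(X)^{-1}$ and $\log\det v_x$ are tame. Also,
$$\sum_{x\in (L^\vee)^r}e^{-c|xv^{1/2}|_z^2}\le\big(e^{d(z,z_0)}\langle v\rangle\big)^C,\qquad\|Q(x)\|\le C\langle v\rangle\,|xv^{1/2}|_z^2 .\tag{3.2}$$

Let $B$ be the Banach space of order zero currents on $\mathcal M(\mathbb C)$ with
$$\|g\|=\sup_ze^{-C_0d(z,z_0)}|g|_z<\infty .$$
We fix $C_0$ large, depending only on $L$. Then (3.1) and (3.2) give
$$\|g(T,\mu,v)q^T\|\le\langle v\rangle^Ce^{-c\|T\|/\langle v\rangle}.\tag{3.3}$$

The quantities $R(xv^{1/2})$ and $P(xv^{1/2})$ are linear in $v$. So, locally uniformly in $\tau$, derivatives in $\tau$ only introduce powers of $1+tR+|xv^{1/2}|_z^2$, which Lemma 3.1 absorbs. Thus $\sum_Tg(T,\mu,v)q^T$ is a smooth $B$-valued function of $\tau$.

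**Lemma 3.2.** *Suppose $g_j$ is bounded in $B$ and converges weakly to $g$. If $a(g_j)=0$ for all $j$, then $a(g)=0$. In particular, $a(B)$ is a Banach space for the quotient norm.*

*Proof.* Pass to a neat Galois cover $X$ of $\mathcal M(\mathbb C)$. Choose a smooth projective toroidal compactification $\bar X$ with normal crossing boundary $\partial X$. Let $E_m$ be the Hilbert space of restrictions to $X$ of Sobolev $H^{-m}$ currents on $\bar X$, and put $E=\bigcup E_m$.

*Step 1: $B$ embeds continuously in some $E_m$.* Let $\epsilon$ be the distance to $\partial X$ for a smooth metric on $\bar X$. By [Mu], the invariant metric has Poincaré growth and is comparable to the smooth metric up to powers of $\epsilon$. Hence $\{\epsilon\ge2^{-j}\}$ is covered by $e^{O(j)}$ unit balls at distance $O(j)$ from $z_0$. The mass of $g\in B$ on this set, in either metric, is at most $e^{O(j)}\|g\|$.

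A test form $\phi$ with compact support in $X$ satisfies $|\phi|\le C\epsilon^N\|\phi\|_{C^N(\bar X)}$. So $|g(\phi)|\le C\|g\|\,\|\phi\|_{C^N}$ for large $N$. Now apply the Sobolev embedding and Hahn–Banach theorems.

*Step 2: $\mathcal H=\ker(\partial\bar\partial|_E)/(\partial E+\bar\partial E)$ has at most countable dimension.* Distributions can be divided by holomorphic monomials. Those supported on $\partial X$ are killed by a power of its local equation. Hence $E$ is the direct limit over $j$ of the spaces of currents on $\bar X$ with values in $\mathcal O(j\partial X)$. Its $\bar\partial$-cohomology is
$$\varinjlim_j H^q\big(\bar X,\Omega^p_{\bar X}(j\partial X)\big),$$
which has countable dimension. By conjugation, so does its $\partial$-cohomology.

In the quotient category of vector spaces modulo those of countable dimension, $E$ is therefore a bounded double complex with exact rows and columns. In any such complex, $\ker\partial\bar\partial=\operatorname{im}\partial+\operatorname{im}\bar\partial$. Indeed, if $\partial\bar\partial u=0$, write $\partial u=\bar\partial u'$. By induction on the second degree, $u'=\partial\alpha+\bar\partial\beta$. Then $u+\bar\partial\alpha$ is $\partial$-closed, hence $\partial$-exact.

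*Step 3: closedness.* Let $N_m=E_m\cap\ker\partial\bar\partial$, and let $u_1,u_2,\dots$ represent a basis of $\mathcal H$. Consider the Banach spaces
$$\Big\{(g,\alpha,\beta,(c_i))\in N_m\times E_j\times E_j\times\mathbb C^j:\ g=\partial\alpha+\bar\partial\beta+\sum_{i\le j}c_iu_i\Big\}.$$
Their images cover $N_m$. By the Baire and open mapping theorems, one of them maps openly onto $N_m$. So $N_m\to\mathcal H$ is continuous with finite-dimensional image.

The space $E_m\cap\ker a$ lies in the Galois invariants of $N_m$, and it contains the invariant part of the kernel of $N_m\to\mathcal H$. It is therefore closed, for every $m$.

Finally, $E_m\to E_{m+1}$ is compact by Rellich's theorem. Hence $g_j\to g$ in the norm of $E_{m+1}$. ∎

## 4. A star product formula

Write $x=(y,w)$ with $y\in V^{r-1}$, and
$$\tau=\begin{pmatrix}\tau'&\zeta\\{}^t\zeta&\tau_1\end{pmatrix},\qquad v_1=\operatorname{Im}\tau_1,\qquad\lambda=\frac{\operatorname{Im}\zeta}{v_1},\qquad v''=\operatorname{Im}\tau'-v_1\lambda\,{}^t\lambda .$$
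Put $W=\sqrt{v_1}\,(w+y\lambda)$ and $j=r-1-\operatorname{rank}y$. Define
$$\eta(y,w,v_1)=\begin{cases}\xi(\sqrt{v_1}\,w)&\text{if }w\notin\operatorname{span}y,\\ 2\log d-\log v_1&\text{if }w\in\operatorname{span}y,\end{cases}$$
where $d$ is the order of $w$ modulo $\sum\mathbb Zy_i$.

The next formula refines [GaS, Theorem 4.10] and its extension in [S]. We need non-compact quotients. We also need the exact constants, which vanish in the Chow groups used in [S].

**Proposition 4.1.** *With sums over $x=(y,w)\in\mu+L^r$ such that $Q(x)=T$,*
$$a\big(g(T,\mu,v)\big)=a\Big(\sum_xg(y,v'')\,\varphi(W)\Big)+a\Big(\sum_x\eta(y,w,v_1)\,\delta_y\,\Omega^j\Big).$$

*Proof.* Let $Y=y^\circ(v''_y)^{1/2}$ be the tuple attached to $(y,v'')$ in (2.2). Then $xv^{1/2}$ is $\mathrm O(r)$-equivalent to $(Y,W,0,\dots,0)$. For $b<\infty$ put
$$\beta_b=\xi_b(Y,W)-\xi_b(Y)\varphi(W)-\varphi_b(Y)\xi_b(W).$$
Write $\nu_1=\nu(\sqrt{t_1}\,Y)$ and $\nu_2=\nu(\sqrt{t_2}\,W)$. By (2.1),
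$$\beta_b=\iint_{1\le t_2\le t_1\le b}(\nu_2\,dd^c\nu_1-\nu_1\,dd^c\nu_2)\,\frac{dt_1dt_2}{t_1t_2}.$$
The integrand equals $\frac i{2\pi}\big(\partial(\nu_2\bar\partial\nu_1)+\bar\partial(\nu_1\partial\nu_2)\big)$. These primitives are equivariant, and for fixed $T$ they have Gaussian decay in $x$. So $\sum\beta_b\Omega^j$, over any $\Gamma$-stable subset of our $x$, lies in $\ker a$.

*Terms with $w\notin\operatorname{span}y$.* Here $\det v/\det v_x=\det v''/\det v''_y$. Thus
$$g(x,v)-g(y,v'')\varphi(W)-\eta\,\delta_y\Omega^j=\lim_{b\to\infty}\beta_b\,\Omega^j .$$
By (3.1), the sums of $\beta_b\Omega^j$ are bounded in $B$ and converge weakly. Lemma 3.2 applies.

*Terms with $w\in\operatorname{span}y$.* Write $W=Yu$ and put $Y^+=Y(1+u\,{}^tu)^{1/2}$. Then $(Y,W)$ is orthogonally equivalent to $(Y^+,0)$, and
$$\det v_x=d^2(1+|u|^2)\det v''_y .$$
Consequently
$$g(x,v)-g(y,v'')\varphi(W)=\Omega^j\Big(\xi(Y^+)\Omega-\xi(Y)\varphi(W)+\big(\eta+\log(1+|u|^2)\big)\varphi(Y^+)\Big).$$
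The quantities $u$ and $\eta$ are tame. So in the sum we may replace $\varphi(Y^+)$ by $\delta_y$, modulo $dd^c$ of a convergent series. It remains to show that $a$ kills the sum of $\Omega^j$ times
$$\xi(Y^+)\Omega-\xi(Y)\varphi(W)+\log(1+|u|^2)\,\delta_y .\tag{4.1}$$

Put $\varepsilon=1$ if $D_y\ne\emptyset$, and $\varepsilon=0$ otherwise. If $\varepsilon=1$, then $|u|$ is determined by $T$ and $v$, so Gaussian decay in $Y$ gives Gaussian decay in $x$. We have
$$\xi_b(Y,W)=\xi_b(Y^+)\Omega+\int_1^b\varphi_t(Y^+)\frac{dt}t,\qquad\varphi_t(Y^+)-\varepsilon\varphi_b(Y)=dd^c\big(\xi(\sqrt t\,Y^+)-\varepsilon\,\xi(\sqrt b\,Y)\big).$$
Hence $a$ kills the sum of $\Omega^j$ times
$$\xi_b(Y^+)\Omega-\xi_b(Y)\varphi(W)+\varphi_b(Y)\int_1^b\big(\varepsilon-e^{-tR(W)}\big)\frac{dt}t .\tag{4.2}$$

If $\varepsilon=1$, the last integral is at most $|u|^2\,bR(Y)$. If $\varepsilon=0$, the span of $Y$ is not positive definite, so $R(Y)\ge\pi\varsigma(Y)^2$. The integral is then at most $e^{-R(W)}\,bR(Y)/(\pi\varsigma(Y)^2)$ in absolute value. In both cases Lemma 3.1 shows that the sums of (4.2) are bounded in $B$.

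If $\varepsilon=0$, the last term of (4.2) tends to $0$. If $\varepsilon=1$, rescale the coordinates normal to $D_y$ by $\sqrt b$. Then $\varphi_b(Y)$ becomes the standard complex Gaussian measure in a variable $\mathbf z$. The mean of $e^{-t|{}^tu\mathbf z|^2}$ for this measure is $(1+t|u|^2)^{-1}$. So the last term tends to
$$\delta_y\int_0^1\Big(1-\frac1{1+t|u|^2}\Big)\frac{dt}t=\log(1+|u|^2)\,\delta_y .$$
Thus (4.2) tends to (4.1), and Lemma 3.2 finishes the proof. ∎

## 5. Arithmetic relations on a special cycle

In §§5 and 6 the variable $\tau$ lies in $\mathbb H_1$.

Put $s=r-1$ and $k'=k-s/2$. Fix $S>0$ of size $s$ and $\mu'$ with $\mathcal Y=\mathcal Z(S,\mu')\ne\emptyset$. If $s=0$, then $\mathcal Y=\mathcal M$ and $\det S=1$. Let $y$ be the universal tuple on $\mathcal Y$, and let $\tilde y\in(L^\vee)^s$ lift $\mu'$.

Give $V\oplus\mathbb Q^s$ the quadratic form $Q(w)-S[\kappa]$, where $S[\kappa]={}^t\kappa S\kappa$. By (S1), the lattice
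$$\Lambda=\{(x+\tilde y\lambda,\lambda):x\in L,\ \lambda\in\mathbb Z^s\}$$
is even. It does not depend on the lift $\tilde y$, and
$$\Lambda^\vee=\{(w,\kappa):w\in L^\vee,\ [\tilde y,w]\equiv2S\kappa\bmod\mathbb Z^s\}.$$
The group $A=\Lambda^\vee/\Lambda$ has order $|L^\vee/L|\det2S$. Let $\rho_A$ be its Weil representation.

Define $\theta(\tau,\zeta):\mathbb C[A]\to\mathbb C[L^\vee/L]$ by
$$\theta(\tau,\zeta)\,\mathfrak e_\alpha=\sum_{(w,\kappa)\in\alpha/L}e\big(\tau S[\kappa]+2\,{}^t\kappa S\zeta\big)\,\mathfrak e_{w+L}.$$
Poisson summation gives the usual law of theta decomposition:
$$\theta\Big(\gamma\tau,\frac\zeta{c\tau+d}\Big)=(c\tau+d)^{s/2}\,e\Big(\frac{cS[\zeta]}{c\tau+d}\Big)\,\rho_L(\gamma)\,\theta(\tau,\zeta)\,\rho_A(\gamma)^{-1}.\tag{5.1}$$
A vector killed by $\theta(\tau,\zeta)$ for all $\zeta$ is zero, by Fourier expansion in $\zeta$.

For $\alpha\in A$ with representative $(w_0,\kappa)$, put
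$$\mathcal Z(m,\alpha)=\mathcal Z(T,\mu),\qquad T=\begin{pmatrix}S&S\kappa\\{}^t\kappa S&m+S[\kappa]\end{pmatrix},\qquad\mu=(\mu',w_0+L).\tag{5.2}$$
The translations $w\mapsto w+y\lambda$ show that this $\mathcal Y$-stack depends only on $(m,\alpha)$. Every nonempty $\mathcal Z(T,\mu)$ over $\mathcal Y$ arises in this way, and $\det T=m\det S$.

Let $d_\alpha$ be the order of $\kappa$ in $\mathbb Q^s/\mathbb Z^s$. Put
$$H(m,\alpha)=h(T,\mu)\quad(m>0),\qquad H(0,\alpha)=h(T,\mu)+2\log d_\alpha\;a(\delta_{\mathcal Z(0,\alpha)}),$$
and $H=\sum H(m,\alpha)q^m\mathfrak e_\alpha$.

On the complex side, let $y\in\mu'+L^s$ satisfy $Q(y)=S$. Write each $w\in L^\vee$ as $w^\perp+y\kappa$ with $w^\perp\perp y$, and let $\alpha(w)$ be the class of $(w,\kappa)$. For a vector $w\neq0$ put $\xi(w,v)=\xi(\sqrt v\,w)$, and put $\xi(0,v)=-\log v$. Define
$$G_y(\tau)=\sum_{w\in L^\vee/y\mathbb Z^s}\xi(w^\perp,v)\,q^{Q(w^\perp)}\mathfrak e_{\alpha(w)},\qquad G=\sum_yG_y\,\delta_y .$$

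Apply (3.1) and (3.2) to the lattice tuples $(y,|A|w^\perp)$, with $y$ scaled by $(\operatorname{tr}S)^{-1/2}$ and the last entry scaled by $\sqrt v/|A|$. Scaling does not change $\delta_y$. It follows that $G$ is a smooth $B$-valued function and
$$\|G(\tau)\|+\|\delta_{\mathcal Y}\|\le\big((2+\operatorname{tr}S)\langle v\rangle\big)^C.\tag{5.3}$$

Let $I$ be the arc of the unit circle from $e^{2\pi i/3}$ to $e^{\pi i/3}$.

**Proposition 5.1.** *For every weakly holomorphic form $f$ of weight $2-k'$ and representation $\rho_A^\vee$,*
$$\sum_{m\ge0,\,\alpha}c_f(-m,\alpha)H(m,\alpha)+a\Big(\int_I\langle f,G\rangle\,d\tau\Big)=0\quad\text{in }\mathcal A^r .$$

*Proof.* Spaces of weakly holomorphic forms for Weil representations have bases with rational coefficients [McG]. So we may assume that $f$ is rational.

Suppose given a line bundle on a cycle $Z$, with a rational section $\sigma$ on the generic fibre. Write $\operatorname{div}(\sigma)\cdot Z$ for the divisor of $\sigma$ on the horizontal components plus the first Chern class on the vertical ones. This is well defined in $\mathsf Z^\bullet$ and additive under tensor products.

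Fix a rational section $\sigma$ of $\omega^{-1}$ on $\mathcal Y_{\mathbb Q}$. Put
$$\mathcal C_f=\sum_{m>0,\,\alpha}c_f(-m,\alpha)[\mathcal Z(m,\alpha)]_{s+1}+\sum_\alpha c_f(0,\alpha)\operatorname{div}(d_\alpha\sigma)\cdot[\mathcal Z(0,\alpha)]_s .$$
Let $n_f$ be the locally constant function $\sum_\alpha c_f(0,\alpha)\mathbf 1_{\mathcal Z(0,\alpha)}$ on $\mathcal Y(\mathbb C)$. Let $\mathbb Q(\mathcal Y)$ be the product of the function fields of the components of $\mathcal Y_{\mathbb Q}$.

By the definition of $\hat c$, it suffices to find $\varpi\in\mathbb Q(\mathcal Y)^\times\otimes\mathbb R$ with
$$\operatorname{div}\varpi=\mathcal C_f\ \text{ in }\mathsf Z^r(\mathcal M)_{\mathbb R},\qquad-\log|\varpi|^2=\int_I\langle f,G_y\rangle\,d\tau-n_f\log\|\sigma\|^2 .\tag{5.4}$$
Here $\operatorname{div}\varpi$ is taken on the closure of $\mathcal Y_{\mathbb Q}$, which is allowed to be empty.

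**Step 1: an auxiliary lattice.** Choose an odd prime $\ell\notin\Sigma$ with $\ell\nmid|A|\,|L^\vee/L|$ and $\ell^2>2\max S_{ii}$. On a cover $\mathcal M'$ as in (S3), the pullback of $\mathcal Y$ splits into open and closed pieces according to the class of $y$ modulo $\ell^2L$. Work on one nonempty piece, and choose $\tilde y$ in its class. Then $Q(\tilde y\lambda)\equiv S[\lambda]\bmod\ell^2$ for $\lambda\in\mathbb Z^s$. Put
$$L_1=\{x\in L:[\tilde y,x]\in\ell\mathbb Z^s\},\qquad\Lambda_1=\{(x+\tilde y\lambda,\lambda):x\in L_1,\ \lambda\in\ell^{-1}\mathbb Z^s\}.$$

The index of $L_1$ in $L$ is $\ell^s$. The lattice $\Lambda_1$ is even, has the same covolume as $\Lambda$, and agrees with $\Lambda$ away from $\ell$. Both are self-dual at $\ell$. Hence $\Lambda_1^\vee/\Lambda_1=A$ canonically, and every class has a representative in $\Lambda^\vee\cap\Lambda_1^\vee$.

Let $(w_0,\kappa)\in\Lambda_1^\vee$ have class $\alpha$. We claim that over our piece
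$$\{w\in V_{w_0+L_1}:\ [y,w]=2S\kappa,\ Q(w)=m+S[\kappa]\}\cong\mathcal Z(m,\alpha).\tag{5.5}$$
Translation by $y\lambda$, with $\lambda\in\ell^{-1}\mathbb Z^s$, reduces this to the case $(w_0,\kappa)\in\Lambda^\vee\cap\Lambda_1^\vee$. In that case $2S\kappa\equiv[\tilde y,w_0]\bmod\ell$. So any $w\in V_{w_0+L}$ with $[y,w]=2S\kappa$ already lies in $V_{w_0+L_1}$, which proves the claim.

Define $\vartheta(\tau):\mathbb C[A]\to\mathbb C[L_1^\vee/L_1]$ by
$$\vartheta(\tau)\,\mathfrak e_\alpha=\sum_{(w,\kappa)\in\alpha/L_1}q^{S[\kappa]}\mathfrak e_{w+L_1},$$
where $\alpha$ is now a coset of $\Lambda_1$. By (5.1) for the data $(L_1,\ell^{-2}S,\tilde y/\ell)$, it is modular of weight $s/2$. The bijection in (5.5), applied to lattice vectors, gives
$$\vartheta(\tau)\,G_y(\tau)=\sum_{w\in L_1^\vee}\xi(w^\perp,v)\,q^{Q(w)}\mathfrak e_{w+L_1}.\tag{5.6}$$

**Step 2: lifting $f$.** We show that $\vartheta(\tau)$ is injective for every $\tau$.

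Suppose it kills $\mathbf c=\sum c_\alpha\mathfrak e_\alpha$. Take $w_0\in L^\vee$ and $\lambda_0,\lambda_1\in\ell^{-1}\mathbb Z^s$. The component at $w_0+\tilde y\lambda_0$ gives
$$\sum_{2S\kappa\,\equiv\,[\tilde y,w_0]\bmod\ell\mathbb Z^s}c_{(w_0,\kappa)}\,e\big(\tau S[\kappa+\lambda_0]\big)=0 .$$
The factor $e(2\,{}^t\kappa S\lambda_1)$ is constant in this sum. Multiply by it and let $w_0$ run over $(\mu+L)/L_1$. We obtain $\theta(\tau,\lambda_0\tau+\lambda_1)\mathbf c=0$.

Let $N$ be the exponent of $L^\vee/L$. In the variable $\zeta_i$, each component of $\theta(\tau,\zeta)\mathbf c$ is a theta function for the lattice $N(\mathbb Z\tau+\mathbb Z)$. Unless it is zero, it has $2S_{ii}N^2$ zeros modulo this lattice. Our grid has $\ell^2N^2$ points in each variable. Treating one variable at a time gives $\theta(\tau,\cdot)\mathbf c=0$, and so $\mathbf c=0$.

The transpose of $\vartheta$ is therefore a surjection of algebraic vector bundles on $\mathrm{Mp}_2(\mathbb Z)\backslash\mathbb H_1$. This stack is the quotient of an affine curve by a finite group. So the transpose is surjective on global sections, that is, on weakly holomorphic forms.

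Since $\vartheta$ has integral coefficients, [McG] gives a rational weakly holomorphic form $F$ of weight $2-k$ for $\rho_{L_1}^\vee$ with $f=F\circ\vartheta$. Explicitly,
$$c_f(-m,\alpha)=\sum_{(w,\kappa)\in\alpha/L_1}c_F(-m-S[\kappa],\,w+L_1).\tag{5.7}$$
Choose such an $F$ for each of the finitely many pieces, and scale $f$ so that (S4) applies to all of them.

**Step 3: improper intersections.** Deepen the level so that special endomorphisms have classes modulo $\ell^NL$, with $N$ large. Only finitely many norms occur below. By positivity and Cauchy–Schwarz, for these norms and large $N$:

* two special endomorphisms with the same norm and class are equal;
* the inner product of two special endomorphisms is determined by their norms and classes.

So each special divisor with prescribed norm and class is an effective Cartier divisor in the scheme $\mathcal M'$. On each intersection of such divisors the Gram matrix is constant.

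The pullback of $\mathcal Y$ is a disjoint union of intersections $\mathcal Y'=\mathcal D_1\cap\dots\cap\mathcal D_s$, and $[\mathcal Y']_s=\mathcal D_1\cdots\mathcal D_s$. Also $\operatorname{div}\psi(F)=\sum c_w\mathcal D_w$, where $w$ is the universal endomorphism on $\mathcal D_w$ and $c_w=c_F(-Q(w),w+L_1)$.

By (S2), $\mathrm{obst}_w$ identifies $\mathcal O(\mathcal D_w)|_{\mathcal D_w}$ with $\omega^{-1}$. Define a rational section $\sigma_w$ of $\mathcal O(\mathcal D_w)$ on $\mathcal Y'_{\mathbb Q}$ as follows. It is $\sigma$ on the components contained in $\mathcal D_w$, and it is the canonical section $1_w$ on the others. We claim that
$$\operatorname{div}(\sigma_w)\cdot[\mathcal Y']_s=\begin{cases}[\mathcal Y'\cap\mathcal D_w]_{s+1}&\text{if }(y,w)\text{ is linearly independent},\\ \operatorname{div}(d\sigma)\cdot[\mathcal Y'\cap\mathcal D_w]_s&\text{if }w=y\kappa\text{, where }\kappa\text{ has order }d\bmod\mathbb Z^s.\end{cases}\tag{5.8}$$

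The first case is the description of $[\,\cdot\,]_{s+1}$ as an intersection product.

For the second case, note that $[\mathcal Y']_s$ depends only on the subscheme $\mathcal Y'$. So we may change $y$ by $\mathrm{GL}_s(\mathbb Z)$ and assume $w=(b/d)y_1$, with $b\ne0$ and $\gcd(b,d)=1$. Then $y_1=de$ and $w=be$ for an integral combination $e$ of $y_1$ and $w$. Thus $\mathcal D_1\cap\mathcal D_w=\mathcal D_e$ as schemes, and
$$\mathcal D_1=\mathcal D_e+\mathcal D',\qquad\mathcal D_w=\mathcal D_e+\mathcal D'',\qquad\mathcal D'\cap\mathcal D''=\emptyset .$$
The identity $\mathrm{obst}_{de}=d\cdot\mathrm{obst}_e$ shows that $(\mathcal O(\mathcal D'),1)|_{\mathcal D_e}\cong(\mathcal O,d)$.

Put $\mathcal E=\mathcal D_2\cdots\mathcal D_s$. Then
$$[\mathcal Y']_s=\mathcal D_e\mathcal E+\mathcal D'\mathcal E,\qquad \mathcal D_e\mathcal E=[\mathcal Y'\cap\mathcal D_w]_s .$$
The first summand contributes $\operatorname{div}(\sigma)\cdot\mathcal D_e\mathcal E$ to (5.8). The generic fibre of $\mathcal D'$ misses $\mathcal D_w$, so the second summand contributes
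$$\mathcal D_w\mathcal D'\mathcal E=\mathcal D_e\mathcal D'\mathcal E=\mathcal D'\mathcal D_e\mathcal E=\operatorname{div}(d)\cdot\mathcal D_e\mathcal E .$$
The commutation holds in the Chow group of the vertical scheme $\mathcal D_e\cap\mathcal D'$, by [F, Theorem 2.4]. This proves (5.8).

**Step 4: restricting the Borcherds product.** By (S4), the section $\psi(F)^{-1}\otimes\bigotimes1_w^{c_w}$ trivializes the line bundle
$$\omega^{-c_F(0,0)}\otimes\mathcal O\big(\textstyle\sum c_w\mathcal D_w\big)$$
on $\mathcal M'$. Dividing $\sigma^{c_F(0,0)}\otimes\bigotimes\sigma_w^{c_w}$ by this trivialization gives a rational function $\varpi'$ on $\mathcal Y'_{\mathbb Q}$.

By (5.8), (5.5) and (5.7), $\operatorname{div}\varpi'$ is the part over $\mathcal Y'$ of the pullback of $\mathcal C_f$. The integer $d$ in (5.8) differs from $d_\alpha$ by a power of $\ell$, which is a unit on $\mathcal M'$.

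We now compute $|\varpi'|$. Let
$$G_1=\sum_{w\in L_1^\vee}\xi(w,v)\,q^{Q(w)}\mathfrak e_{w+L_1}.$$
Then $\partial G_1/\partial\bar\tau=-\frac i{2v^2}\Theta_1$, where $\Theta_1=v\sum e^{-vR(w)}q^{Q(w)}\mathfrak e_{w+L_1}$ is Siegel's theta function.

Apply Stokes' theorem to $\langle F,G_1\rangle\,d\tau$ on the fundamental domain truncated at height $b$ (compare [ES]). The integral along the top edge, from left to right, is $-c_F(0,0)\log b+o(1)$. So, almost everywhere on $D$,
$$\Phi(F)=\int_I\langle F,G_1\rangle\,d\tau=\sum_{w\ne0}c_w\,\xi(w)+\int_I\Big\langle F,\sum_w\Big(\int_v^1e^{-tR(w)}\frac{dt}t\Big)q^{Q(w)}\mathfrak e_{w+L_1}\Big\rangle d\tau .$$

The last integral is smooth on $D$. The first sum converges locally uniformly apart from finitely many singular terms. Indeed, $c_w=0$ for $Q(w)\gg0$, and $|c_w|\le Ce^{C|Q(w)|^{1/2}}$. So the last expression equals $\Phi(F)$ off the divisors $D_w$ with $c_w\ne0$, and limits may be taken termwise.

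At a general point of $D_y$, (S2) gives
$$\varpi'=\lim\ \psi(F)\,\sigma^{c_F(0,0)}\prod_{0\ne w\in L_1^\vee\cap\operatorname{span}y}(\sigma/s_w)^{c_w}.$$
For $w$ in this product, our metric gives $\xi(w,v)+\log\|s_w\|^2\to-\log v$. For $w\notin\operatorname{span}y$, we have $\xi(w,v)=\xi(w^\perp,v)$ on $D_y$. By (5.6) and (5.7), $\varpi'$ satisfies the second equation of (5.4).

Now take the norm from the cover and the root of order equal to its degree. We obtain $\varpi_\ell\in\mathbb Q(\mathcal Y)^\times\otimes\mathbb Q$ satisfying (5.4), except possibly in the summand of $\mathsf Z^r(\mathcal M)$ at $\ell$.

**Step 5: gluing.** Repeat the construction with a second prime $\ell'$. The quotient $u=\varpi_{\ell'}/\varpi_\ell$ has absolute value $1$ on $\mathcal Y(\mathbb C)$. So on each component of $\mathcal Y_{\mathbb Q}$ it lies in $E^\times\otimes\mathbb Q$, where $E$ is the field of constants of that component, and its norm to $\mathbb Q$ is trivial.

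The error $\mathcal C_f-\operatorname{div}\varpi_\ell$ is the part of $\operatorname{div}u$ above $\ell$. As a divisor on $\operatorname{Spec}\mathcal O_E$, this part has arithmetic degree zero, because the norm of $u$ has $\ell$-adic valuation zero.

By finiteness of the class number and Dirichlet's unit theorem, this part is the divisor of some $u'\in E^\times\otimes\mathbb R$ whose archimedean absolute values are all $1$. Then $\varpi=\varpi_\ell\,u'$ satisfies (5.4). ∎

## 6. A uniform lemma in genus one

**Lemma 6.1.** *Let $\rho$ be a finite-dimensional unitary representation of $\mathrm{Mp}_2(\mathbb Z)$ with finite image. Let $G$ be a smooth $\rho$-valued function on $\mathbb H_1$, and let $H=\sum_{m\ge0}H(m)q^m$ be a formal series. Assume that, in weight $k'$, both are invariant under the stabilizer of $\infty$, and that $\bar\partial G$ is invariant under $\mathrm{Mp}_2(\mathbb Z)$. Assume also that*
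$$\mathrm{CT}\langle f,H\rangle+\int_I\langle f,G\rangle\,d\tau=0$$
*for all weakly holomorphic $f$ of weight $2-k'$ for $\rho^\vee$, where $\mathrm{CT}$ denotes the constant term.*

*(a) The series $H$ converges, and $G+H$ is invariant under $\mathrm{Mp}_2(\mathbb Z)$.*

*(b) If $\|G(\tau)\|\le M\langle v\rangle^N$, then*
$$\|H(m)\|\le C(2+m)^C\Big(M+\sum_{m'\le m_0}\|H(m')\|\Big),$$
*where $C$ and $m_0$ depend only on $k'$ and $N$.*

*Proof.* (a) Choose an invariant smooth function $F_0$ equal to $G$ for $v\ge2$. Then $\bar\partial(G-F_0)$ is invariant and vanishes near the cusp.

On the compactified modular curve, $H^1$ vanishes after twisting by a large multiple of the cusp. So there is an invariant smooth function $F$ such that $H'=F-G$ is holomorphic on $\mathbb H_1$ and meromorphic at $\infty$.

The map $\tau\mapsto-1/\tau$ reverses $I$, so $\int_I\langle f,F\rangle\,d\tau=0$. Therefore $\mathrm{CT}\langle f,H-H'\rangle=0$ for all $f$.

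By Serre duality, a formal Laurent series with this property is a weakly holomorphic modular form. This is [B2, Theorem 3.1], applied after multiplying by a power of the discriminant function. This proves (a).

(b) Put $F=G+H$, so that $v^{k'/2}\|F\|$ is invariant. The rectangle $[0,1]\times[\frac14,\frac12]$ is covered by finitely many translates of $[-\frac12,\frac12]\times[\frac{\sqrt3}2,4]$. Compare the $L^2$ norms on the two rectangles and use Parseval's identity:
$$\sum_m\|H(m)\|^2e^{-2\pi m}\le CM^2+C\sum_m\|H(m)\|^2e^{-2\sqrt3\pi m}.$$
Exponents that differ modulo $\mathbb Z$ belong to orthogonal eigenspaces of the translation, so $C$ does not depend on $\rho$.

For a suitable $m_0$, the terms on the right with $m>m_0$ can be absorbed into the left side. So the left side is at most $CM_1^2$, where
$$M_1=M+\sum_{m\le m_0}\|H(m)\| .$$

Cauchy–Schwarz in each eigenspace now gives $\|H(\tau)\|\le CM_1$ for $v\ge\sqrt3/2$. Hence $\|F\|\le CM_1v^N$ on the fundamental domain. By invariance, $\|F\|\le CM_1v^{-N-|k'|}$ for $v\le1$, and the same bound holds for $H=F-G$. Computing $H(m)$ at height $v=1/(1+m)$ proves (b). ∎

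Call a linear functional $\iota$ on $\mathcal A^r$ *admissible* if $\iota\circ a$ is bounded on $B$.

**Corollary 6.2.** *Let $G$ and $H$ be as in §5, and let $\iota$ be admissible. Then Lemma 6.1 applies to $\iota a(G)$, $\iota(H)$ and $\rho_A$. In particular, $\theta(\tau,\zeta)\,\iota(H+a(G))$ transforms under $\mathrm{Mp}_2(\mathbb Z)$ as a Jacobi form of weight $k$, index $S$ and representation $\rho_L$.*

*Proof.* Invariance under the stabilizer of $\infty$ follows from the congruence on the exponents and the symmetry $w\mapsto-w$.

On $D_y$ we have
$$2iv^2\,\theta(\tau,\zeta)\,\frac{\partial G_y}{\partial\bar\tau}=v\sum_{w\in L^\vee}e^{-vR(w)}e\big(\tau Q(w)+[w,y\zeta]\big)\mathfrak e_{w+L}.$$
The right side is Siegel's theta function with characteristics. It transforms as a Jacobi form of weight $k-2$ and index $S$, by [B1, Theorem 4.1]. By (5.1) and the injectivity of $\theta(\tau,\cdot)$, the form $\bar\partial G$ is invariant.

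The remaining hypothesis is Proposition 5.1. ∎

## 7. Proof of the theorem

Let $\mathcal W_r\subset\mathcal A^r$ be the span of $a(B)$ and all the classes $h(T,\mu)$. Put $\mathcal W_0=\mathbb C\cdot[\mathcal M]$. Since $\Omega\wedge$ is bounded on $B$, we have $\hat c\,\mathcal W_{r-1}\subset\mathcal W_r$.

### 7.1. Polynomial growth

**Proposition 7.1.** *The subspace $a(B)$ has finite codimension in $\mathcal W_r$, so that $\mathcal W_r$ is a Banach space by Lemma 3.2. For $T\ge0$,*
$$\|h(T,\mu)\|\le C(2+\operatorname{disc}T)^C .$$

*Proof.* We use induction on $r$. If $T$ is singular, then $h(T,\mu)$ is $\hat c$ of a class of genus $r-1$ with the same discriminant. These classes are covered by the induction hypothesis.

Let $\iota$ be a linear functional on $\mathcal A^r$ such that $\iota\circ a$ on $B$ and $\iota\circ\hat c$ on $\mathcal W_{r-1}$ both have norm at most $1$. For $\Delta\ge2$ put
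$$\mathsf H(\Delta)=1+\max\{|\iota h(T,\mu)|:T>0,\ \det T\le\Delta\}.$$
Only finitely many classes occur in this maximum, by $\mathrm{GL}_r(\mathbb Z)$-invariance and boundedness of denominators.

Let $T>0$ with $\det T\le\Delta$ and $\mathcal Z(T,\mu)\neq\emptyset$. We may assume $T$ is Minkowski reduced. Its diagonal entries then satisfy $c\le t_1\le\dots\le t_r$ and $\prod t_i\le C\Delta$. Write $T$ as in (5.2). Then
$$\det S\le C\Delta^{1-1/r},\qquad\operatorname{tr}S+|A|+m\le C\Delta .$$

Apply Lemma 6.1(b), by way of Corollary 6.2. There are three kinds of terms on the right side.

* The number $M$ is at most $\Delta^C$, by (5.3).
* The coefficients $\iota H(0,\alpha)$ are at most $\Delta^C$. This follows from the induction hypothesis, (5.3) and $d_\alpha\le|A|$, since the relevant singular matrices have discriminant at most $\det S$.
* There are at most $(m_0+1)|A|$ coefficients $H(m',\alpha)$ with $0<m'\le m_0$. They belong to matrices of determinant $m'\det S\le C\Delta^{1-1/r}$.

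Hence there are constants $\Delta_0$ and $C$, independent of $\iota$, with
$$\mathsf H(\Delta)\le\Delta^C\,\mathsf H\big(\Delta^{1-1/(2r)}\big)\qquad(\Delta\ge\Delta_0).$$
On iterating, the exponents form a geometric series. We obtain
$$\mathsf H(\Delta)\le\Delta^{2rC}\,\mathsf H(\Delta_0).\tag{7.1}$$

Let $\mathcal W'$ be spanned by $a(B)$, by $\hat c\,\mathcal W_{r-1}$, and by the finitely many $h(T,\mu)$ with $0<\det T\le\Delta_0$. If $\iota$ vanishes on $\mathcal W'$, apply (7.1) to all multiples of $\iota$. This shows that $\iota$ vanishes on $\mathcal W_r$. So $\mathcal W_r=\mathcal W'$, which proves finite codimension. The norm bound now follows from (7.1) and the Hahn–Banach theorem. ∎

We have $\operatorname{disc}T\le(1+\operatorname{tr}T)^r$. So Proposition 7.1 and (3.3) show that $\widehat\Theta_r(\tau)$ converges absolutely in $\mathcal W_r\otimes\mathbb C[(L^\vee/L)^r]$.

### 7.2. The transformation law

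The group $\mathrm{Mp}_{2r}(\mathbb Z)$ is generated by the Siegel parabolic and the copy of $\mathrm{Mp}_2(\mathbb Z)$ that acts by
$$(\tau',\zeta,\tau_1)\mapsto\Big(\tau'-\frac{c\,\zeta\,{}^t\zeta}{c\tau_1+d},\ \frac\zeta{c\tau_1+d},\ \gamma\tau_1\Big).$$
In $\rho_{L,r}$, this copy acts through $\rho_L$ on the last tensor factor.

Invariance under the parabolic follows from the congruence condition on $T$ and the identity
$$\widehat Z({}^tUTU,\mu U,v)=\widehat Z(T,\mu,Uv\,{}^tU),\qquad U\in\mathrm{GL}_r(\mathbb Z).$$

For $\mathrm{Mp}_2(\mathbb Z)$, it suffices to treat the subseries in which the upper left block $S$ of $T$, and the first $r-1$ cosets $\mu'$, are fixed. By Proposition 4.1, this subseries equals
$$a\Big(\sum_{y\in\mu'+L^{r-1},\ Q(y)=S}g(y,v'')\wedge\sum_{w\in L^\vee}\varphi(W)\,q^{Q(y,w)}\mathfrak e_{w+L}\Big)+J_{S,\mu'}(\tau_1,\zeta)\,e(\operatorname{tr}S\tau').\tag{7.2}$$
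Here $J_{S,\mu'}$ collects the classes $h(T,\mu)$ and the $\eta$-terms. All rearrangements are justified by (3.1), (3.2) and Proposition 7.1.

*The first term.* Write $\zeta=\lambda\tau_1+\lambda'$ with $\lambda'$ real. The inner sum in (7.2) is
$$e\big(\operatorname{tr}S\tau'-{}^t\lambda S\zeta\big)\sum_w\varphi\big(\sqrt{v_1}(w+y\lambda)\big)\,e\big(\tau_1Q(w+y\lambda)+[w+\tfrac12y\lambda,\,y\lambda']\big)\mathfrak e_{w+L}.$$
The first factor is invariant under $\mathrm{Mp}_2(\mathbb Z)$, and so is the matrix $v''$. The sum is the genus one Kudla–Millson theta function with characteristics, which has weight $k$ and representation $\rho_L$ ([KM] and [B1, Theorem 4.1]). So the first term of (7.2) is invariant, as in [S].

*The second term.* There are three cases.

* If $\mathcal Z(S,\mu')=\emptyset$, then $J_{S,\mu'}=0$.
* If it is nonempty and $S>0$, then $J_{S,\mu'}=\theta(\tau_1,\zeta)(H+a(G))$. Note that the constant $2\log d$ in $\eta$ is exactly the constant in $H(0,\alpha)$ produced by (5.8). Corollary 6.2 applies.
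* Otherwise, after a change of basis, $S=\operatorname{diag}(S_0,0_j)$ with $S_0>0$ and $\mu'=(\mu'_0,0)$. Then $J_{S,\mu'}=\hat c^{\,j}J_{S_0,\mu_0'}$. Corollary 6.2 applies in genus $r-j$, since $\iota\circ\hat c^{\,j}$ is admissible whenever $\iota$ is.

Admissible functionals separate the points of $\mathcal W_r$. Hence the $\mathcal W_r$-valued function $\widehat\Theta_r$ is invariant under $\mathrm{Mp}_{2r}(\mathbb Z)$.

### 7.3. Smooth modular representatives

Choose classes $\widehat Z_i$ among the $\widehat Z(T,\mu,1_r)$ that form a basis of $\mathcal W_r/a(B)$. By Proposition 7.1,
$$h(T,\mu)=\sum_ic_i(T,\mu)\widehat Z_i+a\big(g_0(T,\mu)\big),$$
where $c_i(T,\mu)\in\mathbb C$ and $g_0(T,\mu)\in B$ grow polynomially and vanish unless $T\ge0$. Put
$$f_i=\sum_{T,\mu} c_i(T,\mu)\,q^T\mathfrak e_\mu,\qquad\Psi_0=\sum_{T,\mu}\big(g_0(T,\mu)+g(T,\mu,v)\big)q^T\mathfrak e_\mu .$$
By §7.2, the $f_i$ are holomorphic Siegel modular forms. The function $\Psi_0$ is smooth and $B$-valued, of moderate growth, and $\Psi_0|\gamma-\Psi_0$ takes values in $\ker a$ for every $\gamma$.

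Choose a smooth function $\chi\ge0$, supported in a Siegel set, with $\sum_\gamma\chi(\gamma\tau)=1$. Put
$$\Psi_1(\tau)=\sum_{\gamma\in\mathrm{Mp}_{2r}(\mathbb Z)}\chi(\gamma\tau)\,(\Psi_0|\gamma)(\tau).$$
This function is smooth and invariant. It has moderate growth, because only finitely many $\gamma$ contribute on a Siegel set.

The difference $\Psi_1-\Psi_0$ takes values in the closed subspace $B\cap\ker a$, so its Fourier coefficients lie there too. Moreover, $dd^c\Psi_1$ is the Kudla–Millson theta series minus the curvature of $\sum f_i\widehat Z_i$. It is therefore a smooth family of smooth forms, of moderate growth.

It remains to replace currents by forms. Work on a neat Galois cover, and let $\square=\square_\partial=\square_{\bar\partial}$ be the Kähler Laplacian. Let $\mathcal P$ be a properly supported parametrix for $\square^2$. The operators
$$\mathcal K=1-\square^2\mathcal P,\qquad\mathcal K'=\partial\bar\partial\,\mathcal P-\mathcal P\,\partial\bar\partial$$
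are smoothing, the second because $\square$ commutes with $\partial\bar\partial$.

The Kähler identities give $\square^2\equiv\bar\partial^*\partial^*\partial\bar\partial$ modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$. So every current $g$ is congruent to
$$\mathcal Rg=\mathcal Kg+\bar\partial^*\partial^*\big(\mathcal K'g+\mathcal P\,\partial\bar\partial g\big).$$

Let $\Psi$ be the Galois average of $\mathcal R\Psi_1$. It is a smooth family of smooth forms. It is modular in $\tau$, and it has moderate growth on Siegel sets, locally uniformly on $\mathcal M(\mathbb C)$. Since $\mathcal R$ commutes with taking Fourier coefficients,
$$\widehat\Theta_r=\sum_if_i\,\widehat Z_i+a(\Psi)$$
holds coefficient by coefficient. This proves the theorem. ∎
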